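# Short loops in manifolds of positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a lemma of Margulis type for scalar curvature. Let $M$ be a closed Riemannian $n$-manifold and $G$ a finite quotient of $\pi_1(M)$. The metric can be enlarged, with arbitrarily small loss in the lowest eigenvalue of $-4\Delta+\mathrm{scal}$, until at every point the loops up to a prescribed length generate a subgroup of $G$ of rank $O(n\log n)$. It follows that a manifold of positive scalar curvature is assembled from pieces of bounded rank along a complex of dimension $n-2$. This obstruction needs neither a spin structure nor an infinite fundamental group. As an application, the conjectures of Gromov–Lawson and Gromov–Lawson–Rosenberg fail for finite $p$-groups, for every prime $p$ and in every dimension $n\ge5$.

## 1. Introduction

Two criteria have been proposed for a closed spin manifold $M$ of dimension $n\ge5$, with fundamental group $\pi$, to carry a metric of positive scalar curvature.

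**1.1. The conjectures of Gromov–Lawson [GL] and Gromov–Lawson–Rosenberg [R].** According to the first, such a metric exists exactly when the fundamental class of $M$ vanishes in $KO_n(B\pi)$. The second, originally stated for finite $\pi$, replaces this class by its image in $KO_n(C_r^*\pi)$.

The second conjecture holds for the trivial group [St] and for finite groups with periodic cohomology [BGS]. For every finite group it holds after multiplication by enough Bott manifolds [RS]. See [BR, H] for abelian groups. Schick [Sch] disproved it for an infinite group. Dwyer, Schick and Stolz [DSS] disproved both conjectures for torsion free groups and asked what the correct condition might be. These counterexamples use minimal hypersurfaces and need $H^1(M;\mathbb Z)\neq0$.

Recent preprints of OpenAI show that positive scalar curvature forces rational inessentiality [O1] and bounds the Urysohn width in codimension two [O2, O3]. By themselves these results give no topological restriction when $\pi$ is finite. What is missing is control of the groups generated by short loops. Under a lower Ricci bound such control comes from the Margulis lemma of Kapovitch and Wilking [KW]. Under a lower scalar curvature bound it is impossible: for any closed $N$, the product $N\times S^2$ has metrics with $\mathrm{scal}\ge1$ and arbitrarily small diameter.

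We show that control is restored by enlarging the metric. Let $\lambda(g)$ be the lowest eigenvalue of $-4\Delta_g+\mathrm{scal}_g$. The *rank* of a finite group is the least $r$ such that all its subgroups are generated by $r$ elements. Put $r(n)=C_0\,n\log n+1$, where $C_0$ is a sufficiently large absolute constant.

**Theorem 1.2.** *Let $(M,g_0)$ be a closed connected Riemannian manifold of dimension $n\ge2$, and let $\pi_1(M)\to G$ be a homomorphism to a finite group. Given $\lambda<\lambda(g_0)$ and $\ell>0$, there is a metric $g\ge g_0$ with $\lambda(g)>\lambda$ such that, at every point, the loops of $g$-length at most $\ell$ generate a subgroup of $G$ of rank at most $r(n)$.*

The bound is independent of $M$, $G$, $\lambda$ and $\ell$. To state the topological consequence, define the rank of a connected open subset of $M$ to be the rank of the image of its fundamental group in $G$.

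**Theorem 1.3.** *Let $M$ be a closed connected manifold of dimension $n\ge4$ with positive scalar curvature, and let $\pi_1(M)\to G$ be a homomorphism to a finite group. Then $M$ has a finite cover by connected open sets such that*

1. *the nerve has dimension at most $n-2$;*
2. *any union of members with a common point has rank at most $r(n)$.*

Compare dimension three, where an orientable manifold of positive scalar curvature is assembled along a graph from spherical space forms. Theorem 1.3 is a restriction even when all index obstructions vanish.

**Theorem 1.4.** *For every prime $p$ and every $n_0\ge5$ there is a finite $p$-group $\pi$ with the following property. In each dimension $5\le n\le n_0$ there is a closed stably parallelizable manifold $M$ with fundamental group $\pi$ whose class in $KO_n(B\pi)$ is zero and which has no metric of positive scalar curvature.*

**1.5. Addendum to Theorem 1.4.** The universal cover of $M$ does admit positive scalar curvature. For odd $p$ this contradicts Rosenberg's conjecture on groups of odd order [H, Conjecture 1.2]. The connected sum of $M$ with any closed simply connected manifold, spin or not, again has no such metric.

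The proof of Theorem 1.2 relies only on published results. Theorems 1.3 and 1.4 also use the width theorem of the preprint [O3], quoted below as Theorem 2.7. We do not obtain a sufficient condition for positive scalar curvature. Nor do we prove that the groups in Theorem 1.2 can be made nilpotent up to bounded index, as they are in [KW].

## 2. Outline of the proof

The main case concerns one elementary abelian group.

**Theorem 2.1.** *Let $\hat M\to M$ be a finite covering on which $A=(\mathbb Z/p)^r$ acts freely by covering transformations, where $r>C_0n\log n$. Given $g_0$, $\lambda<\lambda(g_0)$ and $\ell$, there is a metric $g\ge g_0$ on $M$ with $\lambda(g)>\lambda$ for which every $A$-orbit in $\hat M$ has diameter at least $\ell$.*

*Proof of Theorem 1.2.* Let $\bar M$ be the principal $G$-covering. Consider the finitely many pairs $K_0\triangleleft K\subset G$ with $K/K_0$ elementary abelian of rank greater than $C_0n\log n$. Apply Theorem 2.1 to the coverings $\bar M/K_0$ in turn, with length $|G|\ell$. Distances only increase, so earlier conclusions persist.

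The elements of $G$ moving a point $x\in\bar M$ by at most $\ell$ generate a group whose orbit through $x$ has diameter less than $|G|\ell$. This group therefore contains no such $K$. By Burnside's basis theorem, its subgroups of prime power order need at most $C_0n\log n$ generators. Finally, a finite group whose Sylow subgroups have $d$ generators has $d+1$ generators [Gu, Lu]. ∎

We first replace distances by energies. Call a map $\Phi$ to a Euclidean space, of any finite dimension, *balanced* if $\sum_{a\in A}\Phi\circ a=0$. For $\Phi$ on $\hat M$, let $e_g(\Phi)$ be the function on $M$ obtained by summing $|d\Phi|_g^2$ over the fibres. Let $\lambda(g,\Phi)$ be the lowest eigenvalue of $-4\Delta_g+\mathrm{scal}_g-e_g(\Phi)$.

**2.2. Energy condition.** For all $\lambda<\lambda(g_0)$ and $\Lambda>0$ there are a metric $g\ge g_0$ and a smooth balanced map $\Phi$ of constant length with $|\Phi|^2\ge\Lambda$ and $\lambda(g,\Phi)>\lambda$.

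In Section 3 we prove the following.

**Proposition 2.3.** *Condition 2.2 implies the conclusion of Theorem 2.1.*

If the condition fails, a certain eigenvalue is bounded above on the metrics $g\ge g_0$. Stretching in a direction of negative weighted Ricci curvature raises this eigenvalue. So nearly maximal metrics should have a limit with nonnegative weighted Ricci curvature. The limit we obtain is of the following kind.

**Definition 2.4.** A *diffusion space of dimension at most $n$* is a compact metrizable space $X$ with a probability measure of full support and a regular, strongly local Dirichlet form $\mathcal E(u)=\int\Gamma(u,u)$, with generator $L$, such that:

1. every matrix $(\Gamma(u_i,u_j))$ has rank at most $n$ almost everywhere;
2. the Bakry–Émery inequality
$$\int\tfrac12\Gamma(u,u)L\varphi-\varphi\,\Gamma(u,Lu)\ge0$$
holds whenever $u,\varphi\in D(L)$, $Lu\in D(\mathcal E)$, $\varphi\ge0$, and $\varphi$, $L\varphi$ are bounded.

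An action of $A$ preserving this structure is *tight* if $\mathcal E(u)+\int(1-|u|)^2$ has a positive lower bound over all balanced maps $u$.

**Theorem 2.5.** *If $A\ne1$ and Condition 2.2 fails, then $A$ has a free tight action on a diffusion space of dimension at most $n$.*

**Theorem 2.6.** *If $(\mathbb Z/p)^r$ has a free tight action on a diffusion space of dimension at most $n$, where $n\ge2$, then $r\le C_0n\log n$.*

These are proved in Sections 5 and 4, respectively. Together with Proposition 2.3 they give Theorem 2.1. For the topological consequences we need one more result.

**Theorem 2.7** ([O3, Theorem 1.1]). *For each $n\ge4$ there is $D_n$ such that every closed connected Riemannian $n$-manifold with $\lambda(g)\ge1$ has a continuous map to a simplicial complex of dimension at most $n-2$ whose fibres have diameter at most $D_n$.*

*Proof of Theorem 1.3.* Scale the given metric so that $\lambda(g_0)>1$. Apply Theorem 1.2 with $\lambda=1$ and $\ell=3(D_n+1)$, and then Theorem 2.7. The preimages of the open stars of a fine subdivision have diameter less than $D_n+1$. Finitely many of their components cover $M$, and this cover satisfies (1). Members with a common point lie in the ball of radius $D_n+1$ about that point. The fundamental group of this ball is generated by loops of length at most $\ell$, which gives (2). ∎

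The following condition makes Theorem 1.3 visible in cohomology. It strengthens the requirement that a class vanish on abelian subgroups, familiar from Bogomolov's work [Bo].

**2.8. Lifting condition for $r$.** The class $\omega\in H^2(G;\mathbb Z/q)$ classifies a central extension $\tilde G\to G$ with a set-theoretic section $s$ that commutes with conjugation and is a homomorphism on every subgroup of rank at most $r$.

This condition is preserved by pulling back along homomorphisms.

**Corollary 2.9.** *Let $M$ be as in Theorem 1.3. If $\omega_1,\dots,\omega_k$ satisfy Condition 2.8 for $r(n)$ and $2k\ge n-1$, then $\omega_1\cdots\omega_k$ pulls back to zero on $M$.*

*Proof.* It suffices to show that each such $\omega$ is, on $M$, pulled back from the nerve of the cover $\{U_i\}$. The class $\omega$ is the obstruction to lifting the $G$-covering to a $\tilde G$-covering. Over a connected open set of rank at most $r(n)$, composing the holonomy with $s$ gives a lift. Since $s$ commutes with conjugation, the isomorphism class of this lift is independent of base points and compatible with restriction.

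Choose these lifts over each $U_i$ and each connected $U_i\cup U_j$, with isomorphisms between them over $U_i$ and over $U_j$. We obtain transition maps on $U_i\cap U_j$, whose triple products form a Čech cocycle for $\omega$. If $U_i\cap U_j\cap U_k\neq\emptyset$, identify all the lifts involved with restrictions of the lift over $U_i\cup U_j\cup U_k$. The chosen isomorphisms are defined over connected sets, so they become constants in $\mathbb Z/q$. Hence the cocycle is constant on each triple intersection and comes from the nerve. ∎

In Section 6 we construct such classes.

**Proposition 2.10.** *Let $\Sigma$ be the closed oriented surface of genus two. For every prime $p$ and every $r$ there are a finite $p$-group $G$, a map $\Sigma\to BG$, and a class $\omega\in H^2(G;\mathbb Z/p^2)$ satisfying Condition 2.8 for $r$, with $\langle\omega,[\Sigma]\rangle=\pm1$.*

*Proof of Theorem 1.4 and Addendum 1.5.* Take $G$ for $r=r(n_0)$. Put $\pi=G^{\lfloor n_0/2\rfloor}\times\mathbb Z/p^2$ and $k=\lfloor n/2\rfloor$. Let $N$ consist of two copies of $\Sigma^k$ if $n$ is even, and of $\Sigma^k\times S^1$ if $n$ is odd. Give it product stable framings. Map it to $B\pi$ factor by factor, sending the circle to a generator of $\mathbb Z/p^2$. Framed surgeries in dimensions $0$ and $1$ turn $N$ into a connected manifold $M$ with fundamental group $\pi$.

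The class $[\Sigma]\in KO_2(BG)$ is torsion, and $K_2(BG)\cong\mathbb Z$ for every finite group [Gr]. So its complexification vanishes, and $2[\Sigma]=0$. By multiplicativity $[M]=[N]=0$ in $KO_n(B\pi)$.

Let $\omega_i$ be the pullback of $\omega$ from the $i$-th factor. The product $\omega_1\cdots\omega_k$, multiplied for odd $n$ by the generator of $H^1(\mathbb Z/p^2;\mathbb Z/p^2)$, takes the value $\pm2\ne0$ on $[M]$. This is unchanged by connected sums with simply connected manifolds. Corollary 2.9 excludes positive scalar curvature.

By transfer, the universal cover has zero class in $KO_n(\mathrm{point})$. It therefore has positive scalar curvature by [St]. ∎

## 3. Stretching procedures

For a metric $g$ and a smooth positive measure $m=e^{-f}d\mathrm{vol}_g$, put
$$R(g,m)=\mathrm{scal}_g+2\Delta f-|\nabla f|^2,\qquad \mathrm{Ric}_m=\mathrm{Ric}_g+\nabla^2f,$$
as in [P]. Let $\mathrm{div}_m$ be the divergence with respect to $m$. The quadratic form of $-4\Delta+\mathrm{scal}$, evaluated on $\psi e^{-f/2}$, equals
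$$\int\big(4|\nabla\psi|^2+R(g,m)\psi^2\big)\,dm.\tag{1}$$
Thus $R(g,m)>\lambda$ implies $\lambda(g)>\lambda$. Conversely, the square of a lowest eigenfunction gives a measure with $R(g,m)=\lambda(g,\Phi)+e_g(\Phi)$.

We enlarge metrics by passing to graphs of prescribed mean curvature. The curvature computation goes back to Schoen and Yau [SY]. Such graphs, with the weighted measure held fixed, are used to enlarge distances in [O1–O3].

**Lemma 3.1.** *For smooth functions $\phi>0$ and $u$ put*
$$g'=g+\phi^2du^2,\qquad W=\sqrt{1+\phi^2|\nabla u|^2},\qquad Y=\phi\nabla u/W,\qquad H=\mathrm{div}_mY.$$

(a) *We have*
$$R(g',m)\ge R(g,m)+H^2+2Y(H)-5|Y|^2|d\log\phi|^2.$$
*If $\phi$ is constant, one may add $|\mathrm{II}|_{g'}^2$ on the right, where $\mathrm{II}=\phi\nabla^2u/W$.*

(b) *Let $h$ be an increasing diffeomorphism from an open interval onto $\mathbb R$, with $h(0)=0$. For every smooth $w$ the equation $H=h(u-w)$ has a smooth solution, and $\min w\le u\le\max w$.*

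*Proof.* (a) Consider a metric $\hat g=N^2dz^2+g_z$ and a measure $\hat m=m_z\,dz$. Let $\nu$, $\mathrm{II}$ and $H=\mathrm{div}_{\hat m}\nu$ be the unit normal, second fundamental form and weighted mean curvature of the levels of $z$. The Gauss equation and the variation formula for mean curvature give
$$R(\hat g,\hat m)=R(g_z,m_z)-|\mathrm{II}|^2-H^2-2\nu(H)-|d\log N|_{g_z}^2.$$
Apply this to $g+\phi^2dt^2$ and $m\,dt$ on $M\times\mathbb R$, once with $z=t$ and once with $z=u-t$. In the second case $N=\phi/W$ and $\nu=Y-(\phi W)^{-1}\partial_t$. With $a=d\log\phi$ and $b=d\log W$ we obtain
$$R(g',m)=R(g,m)+|\mathrm{II}|^2+H^2+2Y(H)+|a-b|^2_{g'}-|a|_g^2.$$
This proves the claim if $a=0$ or $|Y|\ge\frac12$.

Otherwise $W\le2/\sqrt3$. Differentiating $1/W=-\langle\nu,\partial_t/\phi\rangle$ along the graph gives $|b|_{g'}\le W|Y|(|\mathrm{II}|+|Y||a|)$. Since $g'^{-1}=g^{-1}-Y\otimes Y$,
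$$|\mathrm{II}|^2+|a-b|_{g'}^2-|a|^2_g\ge-(1+W)^2|Y|^2|a|^2\ge-5|Y|^2|a|^2.$$

(b) Use the continuity method with data $sw$, $0\le s\le1$. The linearization is invertible because $h'>0$. The equation at the extrema of $u-sw$ confines this function to a fixed compact subinterval of the domain of $h$.

At a minimum of $N=\phi/W$, the variation formula for $H$ gives $Y(H)\le-\mathrm{Ric}_{\hat m}(\nu,\nu)\le C$. Since $Y(H)=h'\cdot(\phi|\nabla u|^2/W-sY(w))$, this bounds $|\nabla u|$ at that point, and hence everywhere. Standard quasilinear elliptic estimates give existence. The last assertion is the maximum principle. ∎

*Proof of Proposition 2.3.* Cover $M$ by open sets $U_1,\dots,U_J$ with $U_\alpha\Subset U'_\alpha$, where the $U'_\alpha$ are discs. Choose smooth $0\le\eta_\alpha\le1$, compactly supported in $U'_\alpha$ and equal to $1$ on $U_\alpha$. Choose $\rho>0$ so that every $g_0$-ball of radius $3\rho$ lies in some $U_\alpha$. Put $E=\max|d\eta_\alpha|_{g_0}$, and fix $\kappa>0$ with $20\kappa E^2\le1$ and $2\kappa J\le1$. Choose constants
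$$b=2(\ell+\pi)(E+2/\rho),\qquad B=b\sqrt J,\qquad \sqrt\Lambda>(\ell/\rho+1)(2B+3\rho/\kappa).$$
Condition 2.2 gives $g\ge g_0$, $\Phi$ and $m$ with $|\Phi|^2\ge\Lambda$ and $R(g,m)>\lambda'+e_g(\Phi)$ for some $\lambda'>\lambda$. We keep $m$ fixed.

*First stretching.* Take a sheet $\sigma$ of $\hat M$ over $U'_\alpha$ and a coordinate of $\Phi|_\sigma$. Let $w$ be a smooth function on $M$ agreeing with this coordinate near the support of $\eta_\alpha$. Solve $H=u-w$ with $\phi=\kappa(\eta_\alpha+\varepsilon)^2$. We have $Y(u)\ge|Y|^2/\phi$ and $5|d\log\phi|^2\le1/\phi$. So $R$ increases by at least
$$(u-w)^2+|Y|^2/\phi-2|Y||dw|\ \ge\ (u-w)^2-\phi|dw|^2.$$
Do this successively for all sheets and coordinates. The total loss is at most $e_g(\Phi)+O(\varepsilon^2)$.

For small $\varepsilon$ we obtain a metric $g_1\ge g$ with $R(g_1,m)\ge\lambda'$, and a vector valued function $u_\sigma$ for each sheet. Over $U_\alpha$, this function is $\kappa^{-1}$-Lipschitz along paths and
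$$R(g_1,m)\ge\lambda'+|u_\sigma-\Phi|_\sigma|^2.$$

Let $Z\subset M$ be the set of points whose $g_1$-ball of radius $\rho$ lies in $\{R(g_1,m)\ge\lambda'+B^2\}$. We claim that for each $x\in\hat M$ there is $a\ne1$ such that every path from $x$ to $ax$ of $g_1$-length at most $\ell$ passes over $Z$.

Suppose not. For each $a\neq1$, subdivide a path avoiding $Z$ into at most $\ell/\rho+1$ pieces of length at most $\rho$. Within distance $\rho$ of each division point choose a point $y_i$ where $R(g_1,m)<\lambda'+B^2$. Take the first to be a fixed point $y$ and the last to be $ay$. Consecutive points are joined by a path of length at most $3\rho$ in one sheet over some $U_\alpha$. Hence
$$|\Phi(y_i)-\Phi(y_{i+1})|\le2B+3\rho/\kappa.$$
So $|\Phi(y)-\Phi(ay)|<|\Phi(y)|$ for all $a$. This is impossible for a balanced map.

*Second stretching.* Choose a smooth $0\le\zeta\le1$, equal to $1$ on $Z$ and supported within distance $\rho$ of $Z$, with $|d\zeta|_{g_1}\le2/\rho$. Then $w_\alpha=(\ell+\pi)\zeta\eta_\alpha$ has $|dw_\alpha|\le b/2$. Successively solve $H=b\tan(u_\alpha-w_\alpha)$ with $\phi=1$. At each step
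$$H^2+2Y(H)\ge H^2-2(b+H^2/b)|dw_\alpha|\ge-2b|dw_\alpha|.$$
The total loss is at most $B^2$ and occurs only where $R(g_1,m)\ge\lambda'+B^2$. So the final metric $g_2$ has $\lambda(g_2)\ge\lambda'$.

Each $u_\alpha$ is $1$-Lipschitz for $g_2$, and $|u_\alpha-w_\alpha|<\pi/2$. A noncontractible loop through a point of $Z\cap U_\alpha$ must leave $U'_\alpha$, so it has $g_2$-length greater than $\ell$. With the claim, this proves the proposition. ∎

## 4. An entropy argument

This section proves Theorem 2.6. The constants $C,c>0$ are absolute. Heat flow gradually forgets the position within an $A$-orbit, losing information $\log|A|$ in total. We show that each character is forgotten near one time scale, and that losses at very different scales occur in almost orthogonal directions. Counting scales by independent directions is also the idea behind the bound on generators in [KW].

By the Gram–Schmidt process on a fundamental domain, there is a gradient $\nabla\colon D(\mathcal E)\to L^2(X;\mathbb R^n)$ commuting with $A$, with $\Gamma(u,v)=\langle\nabla u,\nabla v\rangle$. Put $P_t=e^{tL}$, and let $\|\cdot\|$ be the $L^2$ norm.

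We use Bakry's consequences of Definition 2.4(2), established in this generality by Savaré [Sa, §3.1, Theorem 3.4, Corollary 3.5]:
$$|\nabla P_tu|\le P_t|\nabla u|,\qquad 2t|\nabla P_tu|^2\le P_t(u^2)-(P_tu)^2,\tag{2}$$
$$\big\|\nabla|\nabla u|\big\|\le\|Lu\|,\qquad \|\nabla u\|_4^2\le3\|u\|_\infty\|Lu\|,\tag{3}$$
$$\Big|\int\tfrac12|\nabla u|^2Lv-Lu\cdot\langle\nabla u,\nabla v\rangle\Big|\le\|Lv\|\,\|\nabla u\|_4^2.\tag{4}$$
The second part of (3) follows from the first by integration by parts. Formula (4) is the integrated Hessian bound. In it $v\in D(L)$, while $u$ is vector valued, $u$ and $\nabla u$ are bounded, and $Lu\in D(\mathcal E)$.

The first part of (2) also gives, for $f=P_t1_E$,
$$-f\log f=\int_0^tP_s\Big(\frac{|\nabla P_{t-s}1_E|^2}{P_{t-s}1_E}\Big)ds\ \ge\ t\,\frac{|\nabla f|^2}f.\tag{5}$$

### The time scale of a character

Let $\mathcal I$ be the $\sigma$-algebra of $A$-invariant sets $E$ with $L1_E=0$. Multiplication by $1_E$ commutes with $\nabla$ and $P_t$, so (2)–(5) hold on each such set. For a character $\chi$ of $A$ put
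$$\Theta_\chi(T;E)=\inf\int_E2T|\nabla u|^2+(1-|u|^2)^2.$$
The infimum is over maps $u$ to $\mathbb C^d$, for any $d$, of *type* $\chi$. This means $u\circ a=\chi(a)u$.

**Lemma 4.1.** *There are $\mathcal I$-measurable functions $0\le\theta_T\le1$ with $\Theta_\chi(T;E)=\int_E\theta_T$. They satisfy $\theta_T-\theta_{T/2}\ge c\,\theta_T(1-\theta_T)$.*

*Proof.* Rescale so that $T=1$, and call the functional on $X$ by the name $J$. We have
$$J\big((u\oplus u')/\sqrt2\big)=\tfrac12\big(J(u)+J(u')\big)-\tfrac14\big\||u|^2-|u'|^2\big\|^2.$$
So along any minimizing sequence $|u|^2$ converges in $L^2$ to a function $y$. By radial truncation we may assume $|u|\le1$.

Put $u'=(2-L)^{-1}\big((3-|u|^2)u\big)$. Then $|u'|\le1$, and $|\nabla u'|\le C$ by (2). The map $u'$ minimizes
$$v\mapsto\int2|\nabla v|^2+(1-|u|^2)^2-4(1-|u|^2)\langle u,v-u\rangle+4|v-u|^2.$$
This expression majorizes $J(v)$ for $|v|\le1$, with equality at $v=u$. Hence $J(u')\le J(u)-4\|u'-u\|^2$. Replacing $u$ by $u'$, we get a minimizing sequence to which (4) applies, with
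$$|\nabla u|\le C,\qquad \|Lu+(1-|u|^2)u\|\to0.$$
Consequently $\int_E|\nabla u|^2\to\int_Ey(1-y)$ for $E\in\mathcal I$. The sequence also minimizes on each $E$, because competitors on $E$ and its complement can be pasted together. Thus $\theta_1$ is the conditional expectation of $1-y^2$ given $\mathcal I$, and
$$\int_E(\theta_1-\theta_{1/2})\ge\int_Ey(1-y).$$

Let $z=(1-y)^2$, with conditional expectation $\bar z$. The second term of the integral in (4) tends to $\frac14\int zLv$. Applying (4) on $E$ gives
$$\Big|\int_EzLv\Big|^2\le C\|Lv\|^2\int_Ey(1-y).$$
The function $1_E(z-\bar z)$ is in the closure of the range of $L$. So $\int_E(z-\bar z)^2\le C\int_Ey(1-y)$, and
$$\int_E\bar z(1-\bar z)=\int_Ez(1-z)+\int_E(z-\bar z)^2\le C\int_Ey(1-y).$$
Since $1-y^2=z+2y(1-y)$, the same bound holds for $\int_E\theta_1(1-\theta_1)$. As $E$ is arbitrary, the lemma follows. ∎

The action is free, so there is a measurable function of type $\chi$ and modulus one. Smoothing it shows that $\theta_{2^k}\to0$ as $k\to-\infty$. By the lemma, at almost every point either $\theta_{2^k}=0$ for all $k$, or $\theta_{2^k}\to1$ as $k\to\infty$.

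If at almost every point the first case occurred for some $\chi\ne1$, pasting would contradict tightness. So there is a set in $\mathcal I$ of positive measure on which the second case holds for every $\chi\ne1$. After shrinking it, the first integer $k_\chi$ with $\theta_{2^{k_\chi}}\ge\frac12$ is constant there, for each $\chi\neq1$. Replace $X$ by this set, normalize the measure, and write $\Theta_\chi(T)=\Theta_\chi(T;X)$. The lemma gives
$$\Theta_\chi(2^k)\le C2^{-c(k_\chi-k)}\ \ (k\le k_\chi),\qquad 1-\Theta_\chi(2^k)\le C2^{-c(k-k_\chi)}\ \ (k\ge k_\chi).\tag{6}$$

### Directions in which information is lost

Choose a refining sequence of finite partitions generating the measurable sets, such that $A$ permutes the cells freely. For a cell $i$ put $f_i=P_t1_i$. For an orbit $o$ of cells put $f_o=\sum_{i\in o}f_i$. Define
$$I_t=2t\sum_i\frac{\nabla f_i\otimes\nabla f_i}{f_i},\qquad \bar I_t=2t\sum_o\frac{\nabla f_o\otimes\nabla f_o}{f_o}.$$
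These are Fisher information matrices of the heat kernel; compare [Ba, Ge]. By Cauchy–Schwarz and (2), they increase under refinement and satisfy $0\le\bar I_t\le I_t\le1$. Let $b_t$ be the limit of $I_t-\bar I_t$ along the partitions. It is $A$-invariant.

**Lemma 4.2.** *For $u\in D(L)$ and $t\le T$,*
$$\int b_t(\nabla u,\nabla u)\le Cp^3(t/T)^{1/6}\big(\|\nabla u\|^2+T\|Lu\|^2\big).$$

*Proof.* For an invariant step function $v$ we have $\nabla P_tv=\sum_o(v_o-P_tv)\nabla f_o$. Hence, for any vector field $\xi$,
$$2\langle\xi,\nabla P_tv\rangle\le\bar I_t(\xi,\xi)+\big(P_t(v^2)-(P_tv)^2\big)/2t.$$
Pass to the limit along the partitions, take $\xi=\nabla v$ and integrate. Since $\|v\|^2-\|P_tv\|^2\le2t\mathcal E(v)$, every invariant $v\in D(\mathcal E)$ satisfies
$$\int b_t(\nabla v,\nabla v)\le2\mathcal E(v,v-P_tv).\tag{7}$$

Both sides of the lemma extend to invariant Hermitian forms, so we may assume that $u$ has some type $\chi$. Then $v=u^p/|u|^{p-1}$ is invariant. Polar coordinates show that $|\nabla v|\le p|\nabla u|$ and $b_t(\nabla u,\nabla u)\le b_t(\nabla v,\nabla v)$.

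Let $N^2$ be the bracket on the right of the lemma. For $s\le T$ put
$$w=\sqrt s\,|\nabla u|,\qquad \xi=\frac{|u|^2}{|u|^2+w^2}\nabla v.$$
To justify the differentiations below, add a small constant to $w$ and let it tend to zero afterwards.

Test the Laplacian of each real component $u_j$ of $u$ against $w\arctan(u_j/w)$. Using (3), we obtain
$$\int\frac{w^2|\nabla u|^2}{|u|^2+w^2}\le C\big(\|w\|\|Lu\|+\|\nabla w\|\|\nabla u\|\big)\le C\sqrt s\,\|\nabla u\|\|Lu\|.$$
So $\|\nabla v-\xi\|\le Cp(s/T)^{1/4}N$.

Also $\xi=a(u,w)\nabla u$ for a real $2\times2$ matrix function with $|a|\le p$ and $|Da|\le Cp^2/w$. Hence $\|\mathrm{div}\,\xi\|\le Cp^2N/\sqrt s$. Therefore
$$\mathcal E(v,v-P_tv)\le\big(\|\nabla v-\xi\|+\sqrt t\,\|\mathrm{div}\,\xi\|\big)\|\nabla v\|\le Cp^3N^2\big((s/T)^{1/4}+(t/s)^{1/2}\big).$$
Take $s=t^{2/3}T^{1/3}$ and use (7). ∎

Put $B_k=\int_{2^k}^{2^{k+1}}b_t\,\frac{dt}{2t}$ and $\delta_k=\int_X\mathrm{tr}\,B_k$. Note that $0\le B_k\le1$.

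**Lemma 4.3.** *For every finite nonempty $J\subset\mathbb Z$, we have $\sum_{k\in J}\delta_k\le Cn\log(np|J|)$.*

*Proof.* Fix a partition and a point. Apply (5) to the union of the cells for which a given coordinate of $\nabla\log f_i$ is at least $\sigma>0$ at that point. The sum of the corresponding $f_i$ is at most $e^{-t\sigma^2}$. The same holds with the opposite sign. Thus
$$\sum_if_i|\nabla\log f_i|^4\le Cn^2/t^2.$$

The functions $\psi_i=\sqrt{f_i+\varepsilon}$ solve $\partial_t\psi_i=L\psi_i+|\nabla\psi_i|^2/\psi_i$. Hence
$$\frac d{dt}\sum_i\mathcal E(\psi_i)\le-\sum_i\|L\psi_i\|^2+\frac{Cn^2}{t^2},\qquad \sum_i\mathcal E(\psi_i)\le\frac n{8t}.$$
It follows that $\int_{2^l}^{2^{l+1}}\sum_i\|L\psi_i\|^2\,dt\le Cn^22^{-l}$.

At time $T$, the matrix $8T\sum_i\nabla\psi_i\otimes\nabla\psi_i$ increases to $I_T$ as $\varepsilon\to0$. Apply Lemma 4.2 to the $\psi_i$, integrate in both times, and pass to the limit along the partitions. For $k\ne l$ we get
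$$\int\mathrm{tr}(B_kB_l)\le Cn^2p^3\,2^{-|k-l|/6}.$$
Let $D=\sum_J\delta_k$. For every integer $j\ge1$,
$$D^2\le n\int\mathrm{tr}\Big(\big(\textstyle\sum_JB_k\big)^2\Big)\le n\big((2j+1)D+Cn^2p^3|J|\,2^{-j/6}\big).$$
Choose $j$ to be a suitable multiple of $\log(np|J|)$. ∎

### Proof of Theorem 2.6

For a point $x$ and an orbit $o=Ai$, consider the probability distribution $\varpi(a)=f_{ai}(x)/f_o(x)$ on $A$. Average over $(x,o)$ with weight $f_o(x)$. Let $S(t)$ be the average entropy of $\varpi$, and let $q_\chi(t)$ be the average of $|\hat\varpi(\chi)|$, where $\hat\varpi(\chi)=\sum_a\chi(a)\varpi(a)$. Differentiation gives
$$S'(t)=\frac1{2t}\int\mathrm{tr}(I_t-\bar I_t).$$
So $\delta_k$ is the limit of $S(2^{k+1})-S(2^k)$ along the partitions. The average entropy $S_\chi$ of $\chi_*\varpi$ satisfies the same formula with the cells merged into $\ker\chi$-orbits. Hence $S_\chi'\le S'$.

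We compare $q_\chi$ with $\Theta_\chi$. A step function $u$ of type $\chi$ with $|u|\le1$ satisfies $\int|P_tu|\le q_\chi(t)$. Any $u$ with $|u|\le1$ satisfies $\int|P_tu|\ge\|u\|^2-t\mathcal E(u)$. Thus, along the partitions,
$$\liminf q_\chi(t)\ge1-2\sqrt{\Theta_\chi(t)}.$$
Conversely, $u=\big(\sqrt{f_o}\,\hat\varpi(\chi)\big)_o$ has type $\chi$. It satisfies $|u|\le1$, $\|u\|\ge q_\chi(t)$ and $|\nabla u|^2\le9n/8t$. So
$$q_\chi(t)^2\le1-\Theta_\chi(T)+3nT/t.$$
By (6), for each $j\ge0$ and all sufficiently fine partitions,
$$1-q_\chi(2^{k_\chi-j})\le C2^{-cj},\qquad q_\chi(2^{k_\chi+j})\le C\sqrt n\,2^{-cj}.\tag{8}$$

A distribution on the $p$-th roots of unity with mean $z$ has entropy between $\frac12(1-|z|)$ and $p^{3/2}\sqrt{1-|z|}$. Indeed, let $1-\eta$ be its largest value. Then $\frac12(1-|z|)\le\eta\le\frac14p^2(1-|z|)$, and the entropy lies between $\eta$ and $2\sqrt{p\eta}$.

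By (8), there is therefore an integer $j_0\le C\log(np)$ such that $S_\chi$ increases by at least $\frac14$ between the times $2^{k_\chi-j_0}$ and $2^{k_\chi+j_0}$. Choose a maximal family of the numbers $k_\chi$ with mutual distances at least $2j_0$, and let $N$ be its size. Lemma 4.3 gives $N/4\le Cn\log(2npNj_0)$. Hence $N\le Cn\log(np)$.

Now let $j_1=\lceil C\log(n|A|)\rceil$ with $C$ large, and let $J$ be the union of the integer intervals $[k_\chi-j_1,k_\chi+j_1)$. Then $|J|\le N(4j_0+2j_1)$. For an integer $k$ put $\Xi_k=\{1\}\cup\{\chi:k_\chi>k\}$. Parseval's formula and subadditivity of entropy give, at time $2^k$,
$$-\sum_{\chi\notin\Xi_k}q_\chi\ \le\ S-\log\frac{|A|}{|\Xi_k|}\ \le\ \sum_{\chi\in\Xi_k}S_\chi.$$
If $|k-k_\chi|\ge j_1$ for all $\chi\ne1$, both outer terms have absolute value at most $1/|A|$, by (8).

This applies at both ends of each of the at most $|A|$ maximal intervals of $J$. The set $\Xi_k$ does not change across the gaps between them. It consists of all characters at the bottom and of the trivial character at the top. Summing, we get $\sum_J\delta_k\ge\log|A|-2$.

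Lemma 4.3 now yields $r\log p\le Cn\log(npr)$. Hence $r\le Cn\log(nr)$, and so $r\le C_0n\log n$. ∎

## 5. Construction of a diffusion space

We prove Theorem 2.5. Suppose that Condition 2.2 fails for $\lambda$ and $\Lambda$. Constants may now depend on these data.

Any balanced map $U$ can be *symmetrized* to $|A|^{-1/2}(U\circ a)_{a\in A}$, a balanced map of $A$-invariant length. Embed $\hat M$ in a sphere, subtract the $A$-average, symmetrize and normalize. This gives a balanced map $\beta_0$ of length one. Testing with $\sqrt\Lambda\beta_0$ shows that $\lambda(g)$ is bounded above for $g\ge g_0$.

Fix $c>0$ with $c(\Lambda+1)<\lambda(g_0)-\lambda$, and put
$$J^*=\sup\big(\lambda(g,\Phi)+c|\Phi|^2\big).$$
The supremum is over $g\ge g_0$ and smooth balanced $\Phi$ of constant length with $|\Phi|^2\le\Lambda+1$. We have $\lambda(g_0)\le J^*<\infty$.

For small $\delta>0$ choose $(g^0,\Phi)$ within $\delta^2$ of the supremum. Then $\lambda(g^0,\Phi)>\lambda$, so $|\Phi|^2<\Lambda$. Choose $m$ with $R(g^0,m)=\lambda(g^0,\Phi)+e_{g^0}(\Phi)$.

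### Functions with controlled Hessians

Fix an embedding $\iota$ of $M$ in Euclidean space. Fix a list of pairs $(F_k,\tau_k)$, where $F_k$ is a rational polynomial in $\iota,v_1,\dots,v_{k-1}$ and $\tau_k\in\{1,\frac12,\frac13,\dots\}$. We require that every rational polynomial in $\iota,v_1,v_2,\dots$ occur with every such $\tau$.

Let $\delta_k=c_k\delta$, with constants $c_k\le1$ to be chosen. Define functions $v_k$ and metrics $g^k=g^{k-1}+\delta_k^2dv_k^2$ inductively by Lemma 3.1(b):
$$\mathrm{div}_mZ_k=\frac{v_k-w_k}{\tau_k},\qquad Z_k=\frac{\nabla^{g^{k-1}}v_k}{W_k},\qquad w_k=F_k(\iota,v_1,\dots,v_{k-1}).$$
There are constants $C_k$, independent of $\delta$ and of the $c_l$, such that
$$|v_k|\le C_k,\qquad |dw_k|^2_{g^{k-1}}\le C_k\Big(1+\sum_{l<k}|dv_l|_{g^l}^2\Big).$$
By Lemma 3.1(a), the $k$-th step increases $R$ by at least
$$|\mathrm{II}_k|^2+\delta_k^2\tau_k^{-1}\big(|dv_k|^2_{g^k}-|dw_k|^2_{g^{k-1}}\big).$$
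Choose $c_k$ with $c_k^2C_k/\tau_k\le2^{-k}\min(1,c_1^2,\dots,c_{k-1}^2)$.

Stop after $N$ steps and put $g=g^N$. From now on $\nabla$, norms and $L=\mathrm{div}_m\nabla$ refer to $g$, except that $\mathrm{II}_k$ is measured in $g^k$. We have
$$R(g,m)-e_g(\Phi)+c|\Phi|^2\ge J^*-2\delta^2+Q,\qquad Q=\sum_{k\le N}\big(|\mathrm{II}_k|^2+\tfrac12\delta_k^2|\nabla v_k|^2\big).\tag{9}$$

### Choice of a measure

A lowest eigenfunction can change drastically under a small deformation. We use the minimax method of [F] to find one measure that serves for all deformations.

**Lemma 5.1.** *There is $\psi\ge0$ in $H^1(M)$, with $\int\psi^2dm=1$, such that*
$$\int\Big[4(g^{-1}-h)(d\psi,d\psi)-2\psi\,d\psi(\mathrm{div}_mh)+\big(Q-\mathrm{Ric}_m(h)-C|\nabla h|^2-e_g(\beta)+c|\beta|^2\big)\psi^2\Big]dm\le2\delta^2\tag{10}$$
*for all smooth symmetric tensors $0\le h\le\frac12g^{-1}$ and all smooth balanced $\beta$ of constant length at most one. Here $C$ depends only on $n$.*

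*Proof.* Let $g_h$ be the metric with inverse $g^{-1}-h$. Let $T$ be the difference of the Levi-Civita connections of $g_h$ and $g$, so that $|T|\le C|\nabla h|$. For any smooth positive measure $m'$,
$$\mathrm{Ric}_{m'}(g_h)_{ij}-\mathrm{Ric}_{m'}(g)_{ij}=(\mathrm{div}_{m'}T)_{ij}-T^k_{il}T^l_{jk}.$$
To check this, use coordinates in which $m'$ is Lebesgue measure. There the weighted Ricci tensor is $\partial_k\Gamma^k_{ij}-\Gamma^k_{il}\Gamma^l_{jk}$, in terms of Christoffel symbols. Since $\int R(g,m')\,dm'=\int\mathrm{tr}_g\mathrm{Ric}_{m'}\,dm'$, integration by parts gives
$$\int R(g_h,m')\,dm'\ge\int\big(R(g,m')-\mathrm{Ric}_{m'}(h)-C|\nabla h|^2\big)\,dm'.$$

For $m'=\psi^2m$, the integral of $R(g,m')$ is (1), and $\mathrm{Ric}_{m'}=\mathrm{Ric}_m-2\nabla^2\log\psi$. Take for $m'$ the probability measure given by the lowest eigenfunction for the pair $(g_h,\Phi\oplus\beta)$. This pair is admissible in the definition of $J^*$, and $e_{g_h}\le e_g$. With (9), this proves (10) for one pair $(h,\beta)$ and a function $\psi$ depending on it.

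The left side of (10) is convex in $\psi^2$. It is concave in $(h,\beta)$, if we form convex combinations as $(\sum t_ih_i,\bigoplus\sqrt{t_i}\,\beta_i)$. By separation of convex sets in finite dimensions, any finitely many of the inequalities have a common solution, up to an arbitrarily small error.

The inequality for $(0,0)$ bounds $\psi$ in $H^1$, and each left side is weakly lower semicontinuous. Weak compactness and Rellich's theorem finish the proof. ∎

Taking $h=0$ gives
$$\int(4|\nabla\psi|^2+Q\psi^2)\,dm\le2\delta^2,\qquad \int e_g(\beta)\psi^2dm\ge c-2\delta^2\quad\text{if }|\beta|=1.\tag{11}$$

### Removing large gradients

Fix $N$ and let $\delta\to0$. Put $V^2=\sum_k|\nabla v_k|^2$ and $\mathcal H=\sum_k|\nabla^2v_k|$. On $\Omega=\{V^2\le1/\delta\}$ we have $(1-\delta)g\le g^k\le g$ and $|\nabla g^k|\le2\delta^2V\mathcal H$. Hence
$$|\nabla^2v_k|\le2|\mathrm{II}_k|/\delta_k+C\delta\mathcal H\quad\text{on }\Omega.$$
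Sum over $k$ to absorb the last term, and use (11). We obtain
$$\int|\nabla v_k|^2\psi^2dm\le4/c_k^2,\qquad \limsup_{\delta\to0}\int_\Omega|\nabla^2v_k|^2\psi^2dm\le8/c_k^2.$$

The formula for the inverse metrics gives
$$\nabla v_k-Z_k=(W_k-1)Z_k-\sum_{l\ge k}\delta_l^2\,dv_k(Z_l)\,Z_l.$$
On $\Omega$ the coefficients are $O(\delta^2V^2)$, with gradients $O(\delta^2V\mathcal H)$. The fields $Z_l$ are $O(V)$ and have bounded $m$-divergence. Therefore
$$|Lv_k-(v_k-w_k)/\tau_k|\le C(N)\,\delta\,(1+\mathcal H)\quad\text{on }\Omega.$$

By the pigeonhole principle there is $B\in[\delta^{-1/20},\delta^{-1/10}]$ such that the integral of $\mathcal H^2\psi^2$ over $\{B\le V\le2B\}$ tends to zero. Let $\zeta$ be a fixed cutoff function of $V/B$, equal to $1$ for $V\le B$ and to $0$ for $V\ge2B$. Put $\vartheta=\zeta\psi$. With norms in $L^2(m)$,
$$\int_{\zeta<1}\psi^2dm\to0,\qquad B\|\psi\nabla\zeta\|\to0,\qquad B\|\nabla\vartheta\|\to0.\tag{12}$$
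Integrating $\langle\nabla v_k,\vartheta^2|\nabla v_k|^2\nabla v_k\rangle$ by parts now bounds $\limsup\int|\nabla v_k|^4\vartheta^2dm$ independently of $N$.

Let $u=v_k$ and $\varphi=v_l$, where $F_l$ is positive on $\iota(M)\times\prod[-C_j,C_j]$. Then $\varphi\ge0$. The tensor $h=\zeta^2\varphi\,\nabla u\otimes\nabla u$ is supported in $\Omega$ and satisfies
$$|h|\le C(N)B^2,\qquad |\nabla h|+|\mathrm{div}_mh|\le C(N)B^3(1+\mathcal H).$$
Insert $\delta h$ and $\beta=0$ in (10). This gives $\int\mathrm{Ric}_m(h)\psi^2dm\ge-C(N)\delta B^6=-o(1)$. Bochner's formula and integration by parts yield
$$\int\Big(\tfrac12|\nabla u|^2L\varphi+\varphi(Lu)^2+Lu\,\langle\nabla\varphi,\nabla u\rangle\Big)\vartheta^2dm\ge-o(1).\tag{13}$$
The omitted terms are bounded by a constant times $\int B|\nabla\vartheta|\,\vartheta\,(|\nabla^2u|+|\nabla u|^2+|Lu|)\,dm$. This tends to zero by (12).

### Passage to the limit

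Let $N\to\infty$, choosing $\delta$ so small for each $N$ that all the errors above tend to zero. Push $\vartheta^2m$ forward by
$$x\mapsto\big(x,\ (v_k(x))_k,\ (\langle\nabla v_k,\nabla v_l\rangle(x))_{k,l}\big),$$
setting $v_k=0$ for $k>N$. A subsequence converges weakly to a probability measure on $M\times\prod[-C_k,C_k]\times\mathbb R^{\mathbb N\times\mathbb N}$. Call the last coordinates $\Gamma(v_k,v_l)$. They are bounded in $L^2$ along the sequence, so integrals with linear growth in them converge.

Let $\mathcal A$ be the algebra of polynomials in the $v_k$. Put $Lv_k=(v_k-w_k)/\tau_k$, and extend $\Gamma$ and $L$ to $\mathcal A$ by the chain rules. Integration by parts before the limit gives, for $z,z'\in\mathcal A$,
$$\mathcal E(z,z'):=\int\Gamma(z,z')=-\int zLz',\qquad \Big|\int yLz\Big|\le C_y\,\mathcal E(z)^{1/2}.\tag{14}$$
Here $y$ is a smooth function of $(x,v_k)_{k\le j}$, or a compactly supported smooth function of $(x,v_k,\Gamma(v_k,v_l))_{k,l\le j}$. The second case uses the Hessian bounds.

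We claim that every coordinate is a measurable function of the $v_k$. Let $w$ be a rational polynomial in $\iota$ and the $v_k$. For each $\tau$ the list provides $z_\tau\in\mathcal A$ with $z_\tau-w=\tau Lz_\tau$. By (14),
$$\|z_\tau-w\|^2\le\tau\big(C_w\mathcal E(z_\tau)^{1/2}-\mathcal E(z_\tau)\big).$$
So $z_\tau\to w$ in $L^2$ with bounded energy. This proves the claim for $\iota$.

If moreover $w\in\mathcal A$, then
$$\|z_\tau-w\|^2+\tau\mathcal E(z_\tau-w)=\tau\int(z_\tau-w)Lw.$$
Thus $Lz_\tau$ is bounded in $L^2$ and $\mathcal E(z_\tau-w)\to0$. By (14), $Lw$ is the weak limit of the functions $Lz_\tau\in\mathcal A$. Taking $w=v_kv_l$ proves the claim for $\Gamma(v_k,v_l)$.

Let $X$ be the support of the marginal measure on $M\times\prod[-C_k,C_k]$. By (14) the form is closable. By the chain rule its closure is a strongly local Dirichlet form with carré du champ $\Gamma$; see [BH, Chapter I]. Its domain contains the polynomials in $\iota$ and the $v_k$, so it is regular. Its generator extends $L$. Condition 2.4(1) passes to the limit.

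Inequality (13) gives 2.4(2) for $u=(1-L)^{-1}w$ and $\varphi=(1-\tau L)^{-1}w'$, where $w$ and $w'>0$ are rational polynomials. Approximate a general $w$ in $D(\mathcal E)$, and a general bounded $w'\ge0$ boundedly almost everywhere. Then let $\tau\to0$. This proves 2.4(2) in general, so $X$ is a diffusion space.

For smooth $w$ on $M$ we have $|\nabla w|\le\max|dw|_{g_0}$ on $X$. Indeed, $|\int w\,\mathrm{div}\,\xi|\le\max|dw|_{g_0}\int|\xi|$ passes to the limit for the fields $\xi=\sum z_i\nabla z_i'$ with $z_i,z_i'\in\mathcal A$.

### The covering

Put $\hat X=X\times_M\hat M$, with the lifted and normalized measure. The group $A$ acts freely on it. Smooth partitions of unity on $M$ have bounded gradients on $X$, so the form lifts sheet by sheet to a regular, strongly local form satisfying 2.4(1). To lift 2.4(2) we need better cutoff functions.

**Lemma 5.2.** *For open sets $U\Subset U'\subset M$ there is $\eta\in D(L)$ on $X$, with $0\le\eta\le1$ and bounded gradient, equal to $1$ over $U$ and to $0$ over the complement of $U'$.*

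*Proof.* Choose a smooth $w$ equal to $2\pi$ on $U$ and to $0$ outside $U'$, with $|\nabla w|\le K$. Put $b=K^2/2$. Let $h_j$ agree with $\tan$ on the interval about zero where $\tan'\le j$, and have slope $j$ elsewhere. The map
$$v\mapsto(1-L/bj)^{-1}\big(v-h_j(v-w)/j\big)$$
is a contraction of $L^2$. By (2) it preserves the closed set $\{|\nabla v|\le K\}$. Its fixed point solves $Lv=b\,h_j(v-w)$.

Test this equation against $h_j(v-w)$ and use $h_j'\le1+h_j^2$. We get $\|h_j(v-w)\|\le1$. A weak limit as $j\to\infty$ lies in $D(L)$ and satisfies $|\nabla v|\le K$ and $|v-w|\le\pi/2$. Take for $\eta$ a suitable smooth function of $v$. ∎

Let $\mathcal B(u,\varphi)$ be the integral of the bracket in (13), formed on $X$ or $\hat X$. Smoothing by the semigroup and using (3) shows that $\mathcal B(u,\varphi)\ge0$ on $X$ for all bounded $u,\varphi\in D(L)$ with $\varphi\ge0$.

On $\hat X$, Lemma 5.2 gives a partition of unity $\eta_\sigma$, and functions $\eta'_\sigma$ equal to $1$ near their supports, each supported in one sheet. For bounded $u,\varphi\in D(L)$ on $\hat X$, the products $\eta'_\sigma u$ and $\eta_\sigma\varphi$ define bounded elements of $D(L)$ on $X$. If $\varphi\ge0$, then
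$$\mathcal B(u,\varphi)=\sum_\sigma\mathcal B(\eta'_\sigma u,\eta_\sigma\varphi)\ge0.$$
Truncating $(1-L)u$ removes the boundedness assumption on $u$. So $\hat X$ is a diffusion space of dimension at most $n$.

It remains to prove tightness. Suppose that $u$ is balanced on $\hat X$ and $\mathcal E(u)+\int(1-|u|)^2<\varepsilon$. Take a smooth partition of unity $\rho_\sigma$ on $\hat M$ subordinate to sheets. Over the support of $\rho_\sigma$, approximate $u$ in the norm of $D(\mathcal E)$ by a map $z_\sigma$ with components in $\mathcal A$.

At all late stages of our sequence, $U=\sum\rho_\sigma z_\sigma$ is a smooth, uniformly bounded map on $\hat M$, and
$$\nabla U=\sum_\sigma\rho_\sigma\nabla z_\sigma+\sum_{\sigma,\sigma'}\rho_{\sigma'}(z_\sigma-z_{\sigma'})\nabla\rho_\sigma.$$
The gradients $\nabla\rho_\sigma$ are uniformly bounded, because $g\ge g_0$. Subtract the $A$-average from $U$ and multiply by $\zeta$. If the approximations are close enough, (12) shows that the resulting balanced map, again called $U$, eventually satisfies
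$$\int_{\hat M}\big(|\nabla U|^2+(1-|U|)^2\big)\psi^2dm\le C\varepsilon.$$

Symmetrize $U$. Let $\zeta_1$ be a cutoff function of $|U|$, equal to $1$ for $|U|\le\frac12$ and to $0$ for $|U|\ge\frac34$. Normalizing $U\oplus\zeta_1\beta_0$ gives a balanced map $\beta$ of length one with $\int e_g(\beta)\psi^2dm\le C\varepsilon$. Here $C$ is independent of $u$. By (11), $\varepsilon\ge c/C$. This proves Theorem 2.5. ∎

## 6. Construction of groups satisfying the lifting condition

We prove Proposition 2.10. Let $\Pi$ be the pro-$p$ completion of $\pi_1(\Sigma)$. It is a Demushkin group: its open subgroups need at least four generators, and its closed subgroups of infinite index are free pro-$p$ groups [Se, I.4.5 and its exercises]. So any two elements generate a free pro-$p$ group.

A nonabelian free pro-$p$ group has no nontrivial procyclic normal subgroup. We deduce two facts.

1. The map $g\mapsto g^p$ is injective on $\Pi$.
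2. If $g\ne1$, $a\in\mathbb Z_p^\times$ and $hg^ah^{-1}=g$, then $g$ and $h$ lie in a procyclic subgroup, and $a=1$.

Choose $x,y\in H^1(\Sigma;\mathbb Z/p^2)$ with $\langle x\cup y,[\Sigma]\rangle=1$. They define a homomorphism $\Pi\to(\mathbb Z/p^2)^2$. Pull back the Heisenberg group over $\mathbb Z/p^2$ to a central extension $\tilde\Pi\to\Pi$ with kernel $\mathbb Z/p^2$. Its class restricts to $\pm x\cup y$ on $\Sigma$.

The profinite group $W=\Pi\times\mathbb Z_p^\times$ acts on $\Pi$ and $\tilde\Pi$ by $(h,a)g=hg^ah^{-1}$.

*An equivariant section.* Every $g\in\Pi$ has a lift $\tilde g$ fixed by the stabilizer of $g$ in $W$. For $g=1$ take $\tilde g=1$. Otherwise use fact 2, noting that the preimage of a procyclic subgroup is abelian.

If $U$ is a small open and closed neighborhood of $\tilde g$, then $WU$ projects injectively to $\Pi$. If not, there are $u_j,u_j'\to\tilde g$ and $w_j\to w$ such that $w_ju_j\ne u_j'$ have the same image. Then $w$ fixes $g$, and hence $\tilde g$. This contradicts the local injectivity of the projection.

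The images of the sets $WU$ are open, closed and invariant. Finitely many cover $\Pi$. Making them disjoint gives a continuous $W$-equivariant section $s_0$.

*Compatibility with $p$-th powers.* Let $d\colon\Pi\to\mathbb Z/p^2$ be continuous and equivariant. We claim that there is a continuous equivariant $e$ with $e(g^p)=d(g)$. By fact 1, this formula defines $e$ on the closed invariant set of $p$-th powers. Extend it to a locally constant function. Since $W$ is compact, the extension is equivariant on an invariant open and closed neighborhood of that set. Put $e=0$ outside.

Now take $d(g)=s_0(g^p)s_0(g)^{-p}$. Solve $e_1(g^p)=d(g)$ and $e_2(g^p)=e_1(g)$. Then $e=e_1+pe_2$ satisfies $e(g^p)-p\,e(g)=d(g)$. So the section $s=s_0\cdot e^{-1}$ is equivariant and commutes with $p$-th powers. It follows that $s$ is a homomorphism on every procyclic subgroup.

*A finite quotient.* The pairs $(g,h)$ with $s(gh)\ne s(g)s(h)$ form a compact set. Each of them generates a nonabelian free pro-$p$ group, which has open subgroups needing more than $r$ generators. So each generates a group of rank greater than $r$ in some finite quotient of $\Pi$. This property is open and persists in larger finite quotients. By compactness one quotient $G$ serves for all these pairs.

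The Heisenberg component of $s$ is locally constant. After enlarging $G$, we may assume that it factors through $G$. Then the extension and the section descend to $G$. The section commutes with conjugation and is a homomorphism on every subgroup of rank at most $r$. This proves Proposition 2.10. ∎
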